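\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Db}{\mathrm{D}^b}
\newcommand{\HB}{\mathcal{H}om_B}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
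\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{numero}[theorem]{}

\begin{document}
\title[A category without bounded $t$-structures]{A smooth and proper category without bounded $t$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any algebraically closed field, we construct a smooth projective fourfold whose bounded derived category has an admissible subcategory with no bounded $t$-structure. In particular, a smooth and proper dg category need not carry a bounded $t$-structure. The obstruction is a numerical invariant, the \emph{generic degree}, attached to any bounded $t$-structure on a category which is linear over a curve of positive genus. As applications we obtain a phantom category without bounded $t$-structures, and a finite-dimensional algebra with acyclic quiver whose derived category has a semiorthogonal component without bounded $t$-structures.
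\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A bounded $t$-structure, in the sense of Be{\u\i}linson, Bernstein and Deligne \cite{BBD}, exhibits an abelian category out of which a given triangulated category is built by shifts and extensions. Once one $t$-structure $\cD$ is known, many others follow. Happel, Reiten and Smal\o\ \cite{HRS} tilt $\cD$ along a torsion pair in its heart, and Polishchuk \cite{Po} showed that this accounts for all the $t$-structures lying between $\cD$ and $\cD[1]$. Fiorot, Mattiello and Tonolo \cite{FMT} proved that iterated tilting reaches every $\cD$-filterable $t$-structure of finite gap. All these results are relative to a first $t$-structure. They leave aside the question which comes before any classification: \emph{is there a bounded $t$-structure at all?}

For arbitrary triangulated categories there are well-known obstructions. They come from negative Calabi--Yau dimension \cite{HJY}, from negative $K$-theory \cite{AGH}, and from singularities \cite{Ne}. The question is most significant for smooth and proper dg categories, the noncommutative smooth projective varieties, and above all for the admissible subcategories of $\Db(\mathrm{coh}\,X)$ with $X$ smooth and projective. These categories are regular and their negative $K$-groups vanish. Since bounded $t$-structures on the components of a semiorthogonal decomposition of $\Db(\mathrm{coh}\,X)$ can be glued, here one is asking for a converse of the gluing theorem of \cite{BBD}.

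Some finer structures are known to be missing in general. Chang, Jin and Schroll \cite{CJS} found a smooth and proper category without silting objects, and Haiden and Wu \cite{HW} one whose Grothendieck group has positive rank and which has no stability conditions. For $t$-structures the evidence points the other way. Kuznetsov, Liu and Perry \cite{KLP} have recently induced bounded $t$-structures on many semiorthogonal components. These include most of the known phantom categories, for which the problem was raised by Sosna \cite{So}. To our knowledge, no smooth and proper category without bounded $t$-structures was known.

Here we show that such categories exist. More precisely:
\begin{enumerate}
\item over any algebraically closed field there are an elliptic curve $B$, a fourfold $X$ obtained from $\bP^3\times B$ by three blow-ups with smooth centres, and a semiorthogonal decomposition
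\[\Db(\mathrm{coh}\,X)=\langle \Db(\mathrm{coh}\,B),\Db(\mathrm{coh}\,B),\cA\rangle\]
such that \emph{$\cA$ has no bounded $t$-structure} (Theorem~\ref{thm:main});
\item the same holds for the exterior product of $\cA$ with any non-zero admissible subcategory of the derived category of a smooth projective variety; over $\mathbb C$ this gives a phantom category without bounded $t$-structures (Theorem~\ref{thm:product} and Corollary~\ref{cor:phantom});
\item there is a finite-dimensional $\mathbb C$-algebra $\Lambda$ with acyclic quiver such that an admissible subcategory of $\Db(\mathrm{mod}\,\Lambda)$ has no bounded $t$-structure (Corollary~\ref{cor:algebra}).
\end{enumerate}
No noetherianity, and no compatibility with the geometry, is required of the $t$-structures. The proof of (1) uses only standard facts on semiorthogonal decompositions. Point (3) follows from (2) through embedding theorems of Efimov and Orlov.

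The mechanism is the following. Take a family of threefolds over $B$ in which two rational curves with normal bundle $\cO(-1)^{\oplus 2}$ are disjoint in the generic fibre and collide over two points $p$ and $q$. A collision forces every bounded $t$-structure to place the two curves in almost the same degree. On the generic fibre, however, a spherical twist shifts one curve and leaves the other fixed. If we reglue the category at $q$ by the square of this twist, the constraints imposed by $p$ and by $q$ contradict each other.

There are five sections.

Section 1 fixes the notation and collects what we need on $t$-structures and on categories linear over a curve.

Section 2 studies an arbitrary $t$-structure on a category linear over a curve of positive genus. Its truncation functors preserve the objects supported on finitely many fibres (Theorem~\ref{thm:curve}), and its twist by an effective divisor is a Happel--Reiten--Smal\o\ tilt (Corollary~\ref{cor:tilt}).

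Section 3 introduces the generic degree and derives from it an obstruction to the existence of bounded $t$-structures (Theorem~\ref{thm:obstruction}).

Section 4 contains the construction of $X$ and $\cA$, and the proof of the main theorem.

Section 5 gives the applications to phantom categories, to finite-dimensional algebras and to iterated tilts.

\section{Preliminaries}

\textbf{I. Notations.}
We work over an algebraically closed field $k$. For a variety $X$ we put $\Db(X):=\Db(\mathrm{coh}\,X)$. Pull-backs, push-forwards, duals and tensor products are derived. Subcategories are strictly full, and we write $\Hom^\bullet(A,A')=\bigoplus_i\Hom(A,A'[i])[-i]$.

In a semiorthogonal decomposition $\langle\cA_1,\dots,\cA_n\rangle$ there are no non-zero morphisms from $\cA_j$ to $\cA_i$ for $j>i$. A triangulated subcategory is \emph{admissible} if its inclusion has both adjoints. Let $X$ be smooth and projective over a field. Then every semiorthogonal component $\cG$ of $\Db(X)$ is admissible. If $\bR$ is the right adjoint of the inclusion, then $\bR(-\otimes\omega_X[\dim X])$ is a Serre functor of $\cG$, and in particular an exact autoequivalence \cite{BK,BV}. With its natural enhancement, $\cG$ is a smooth and proper dg category \cite{Or2}.

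\bigskip

\textbf{II. $t$-structures.}
We write $\cD=(\cD^{\leq0},\cD^{\geq0})$ for a $t$-structure on a triangulated category $\cC$, we set $\cD^{\leq n}=\cD^{\leq0}[-n]$ and $\cD^{\geq n}=\cD^{\geq0}[-n]$, and we denote by $\delta^{\leq n}$, $\delta^{\geq n}$ the truncation functors. An object is \emph{bounded} if it lies in $\cD^{\geq -n}\cap\cD^{\leq n}$ for some $n$, and $\cD$ is \emph{bounded} if all objects are. Following \cite{FMT}, a pair $(\cD,\cT)$ has \emph{finite gap} if $\cD^{\leq -n}\subseteq\cT^{\leq0}\subseteq\cD^{\leq n}$ for some $n$. By \cite{Po}, one has $\cD^{\leq-1}\subseteq\cT^{\leq0}\subseteq\cD^{\leq0}$ exactly when $\cT$ is the tilt of $\cD$ along a torsion pair in its heart.

\bigskip

\textbf{III. Categories linear over a curve.}
Let $B$ be a smooth projective connected curve, with generic point $\eta$ and function field $K$. Let $f\colon X\to B$ be a surjective, hence flat, morphism from a smooth projective variety. For $A,A'\in\Db(X)$, $F\in\Db(B)$ and a divisor $\Delta$ on $B$ we put
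\[
A\otimes F:=A\otimes f^*F,\qquad A(\Delta):=A\otimes\cO_B(\Delta),\qquad
\HB(A,A'):=f_*(A^\vee\otimes A').
\]
The restriction of $A$ to the generic fibre $X_\eta$ is denoted by $A_\eta$. For a closed point $b\in B$ we denote by $\cO_b$ its structure sheaf and by $F|_b$ the derived fibre of $F$. Recall that $\cO_b^\vee\cong\cO_b[-1]$. The projection formula and base change give
\begin{gather}
\RHom(A\otimes F^\vee,A')\cong\RHom(A,A'\otimes F)\cong\mathbf R\Gamma(B,\HB(A,A')\otimes F),\label{eq:proj}\\
\HB(A,A')|_b\cong\RHom(A,A'\otimes\cO_b)\cong\RHom_{X_b}(A|_{X_b},A'|_{X_b}).\label{eq:fibre}
\end{gather}
The generic stalk of $\HB(A,A')$ is $\RHom(A_\eta,A'_\eta)$. Hence, by semicontinuity,
\begin{equation}\label{eq:semi}
H^0(\HB(A,A')|_b)=0\ \text{ for some }b\quad\Longrightarrow\quad\Hom(A_\eta,A'_\eta)=0.
\end{equation}
Since $K$ is the union of the sheaves $\cO_B(\Delta)$ with $\Delta$ effective, we also have
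\begin{equation}\label{eq:colim}
\Hom(A_\eta,A'_\eta)\cong\varinjlim_\Delta\Hom(A(-\Delta),A')\cong\varinjlim_\Delta\Hom(A,A'(\Delta)).
\end{equation}

An object $A$ is \emph{vertical} if $A_\eta=0$, that is, if $A\otimes\cO_b\neq0$ for only finitely many $b$. A vertical object is a finite direct sum of objects supported on single fibres. It satisfies $A(\Delta)\cong A$ for every $\Delta$, because $\cO_B(\Delta)$ is trivial on a neighbourhood of any finite set.

\begin{definition}
A subcategory $\cA$ of $\Db(X)$ is \emph{linear} if it is triangulated, closed under direct summands, and stable under $-\otimes F$ for all $F\in\Db(B)$. An exact $k$-linear equivalence $\Theta$ between linear subcategories is a \emph{linear equivalence} if $\Theta(A\otimes F)\cong\Theta(A)\otimes F$ for all $A$ and $F$.
\end{definition}

We do not ask these isomorphisms to be natural. A linear equivalence preserves vertical objects, and its inverse is linear. By \eqref{eq:fibre} it satisfies
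\begin{equation}\label{eq:linear}
\HB(\Theta A,\Theta A')|_b\cong\HB(A,A')|_b.
\end{equation}

\bigskip

\textbf{IV. Relative exceptional objects.}
An object $E\in\Db(X)$ is \emph{$B$-exceptional} if $\HB(E,E)|_b\cong k$ for every closed point $b$. Equivalently, the unit $\cO_B\to\HB(E,E)$ is an isomorphism; equivalently, the functor $F\mapsto E\otimes F$ is fully faithful. We denote the image of this functor by $\langle E\rangle_B$. By \eqref{eq:proj} its left adjoint is $\HB(-,E)^\vee$. We get a semiorthogonal decomposition into linear subcategories
\[
\Db(X)=\bigl\langle\langle E\rangle_B,{}^\perp E\bigr\rangle,\qquad {}^\perp E:=\{A\mid\HB(A,E)=0\},
\]
with decomposition triangles
\begin{equation}\label{eq:mutation}
\bR_E(A)\to A\to E\otimes\HB(A,E)^\vee\stackrel{+1}\to.
\end{equation}
Here $\bR_E$ is the right adjoint of the inclusion of ${}^\perp E$. By the uniqueness of decomposition triangles, $\bR_E(A\otimes F)\cong\bR_E(A)\otimes F$. For the same reason, \eqref{eq:mutation} restricts on $X_\eta$ to the analogous triangle for the exceptional object $E_\eta$.

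\section{$t$-structures over a curve of positive genus}

From now on $B$ has genus at least $1$. In this section $\cA$ is a linear subcategory of $\Db(X)$ and $\cD$ is any $t$-structure on $\cA$.

\begin{lemma}\label{lem:algebra}
Let $\cE$ be a coherent sheaf of unital $\cO_B$-algebras with $\cE_\eta\neq0$. Then $H^1(B,\cE)\neq0$.
\end{lemma}
\begin{proof}
The torsion subsheaf of $\cE$ is an ideal, and dividing by it does not change $H^1$. So we may assume that $\cE$ is locally free of rank $r>0$. Suppose that $H^1(B,\cE)=0$.

Let $J$ be the Jacobian of $B$, let $\cP$ be a Poincar\'e bundle on $B\times J$, and let $\cE_J$ be the pull-back of $\cE$ to $B\times J$. By cohomology and base change, the unit $1\in H^0(B,\cE)$ extends to a section $s$ of $\cE_J\otimes\cP$ over $B\times U$, for an open neighbourhood $U$ of $0\in J$. Multiplication by $s$ is a morphism of vector bundles $\cE_J\to\cE_J\otimes\cP$ over $B\times U$, and it is an isomorphism along $B\times\{0\}$. Since $B$ is proper, it is an isomorphism after shrinking $U$.

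Thus $\cE\cong\cE\otimes L$ for every $L\in U(k)$. Taking determinants we get $L^{\otimes r}\cong\cO_B$. This is impossible, because $U(k)$ is infinite and $J$ has finitely many $r$-torsion points.
\end{proof}

\begin{theorem}\label{thm:curve}
The following hold.
\begin{enumerate}
\item The truncations of a vertical object of $\cA$ are vertical.
\item If $A\in\cD^{\leq m}$, then $A\otimes\cO_b\in\cD^{\leq m}$ for every closed point $b$.
\item If $A\in\cD^{\leq m}$ and $N\in\cD^{\geq m+2}$, then $H^0(\HB(A,N)|_b)=0$ for every closed point $b$. In particular $\Hom(A_\eta,N_\eta)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $C\in\cA$ be vertical, and put $A:=\delta^{\leq0}C$ and $N:=(\delta^{\geq1}C)[-1]$. In the triangle $N\to A\to C\stackrel{+1}\to$ the first morphism is an isomorphism on $X_\eta$. It suffices to prove that $A_\eta=0$.

Let $\cI$ and $\cE$ be the cohomology sheaves in degree zero of $\HB(A,N)$ and $\HB(A,A)$. A bounded complex of coherent sheaves on $B$ is the sum of its shifted cohomology sheaves. So $H^1(B,\cI)$ is a direct summand of
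\[\Hom(A,N[1])=\Hom(\delta^{\leq0}C,\delta^{\geq1}C)=0.\]
The induced morphism $\cI\to\cE$ has torsion cokernel. The functor $H^1(B,-)$ is right exact and vanishes on torsion sheaves, hence $H^1(B,\cE)=0$. But $\cE$ is a coherent sheaf of $\cO_B$-algebras with generic stalk $\End(A_\eta)$. Lemma~\ref{lem:algebra} gives $A_\eta=0$.

(2) The object $N:=\delta^{\geq m+1}(A\otimes\cO_b)$ is vertical by (1), so $N(b)\cong N$. The triangle
\[N(b)[-1]\to N\otimes\cO_b^\vee\to N\stackrel{+1}\to\]
shows that $N\otimes\cO_b^\vee\in\cD^{\geq m+1}$. Therefore
\[\Hom(N,N)\cong\Hom(A\otimes\cO_b,N)\cong\Hom(A,N\otimes\cO_b^\vee)=0,\]
and $N=0$.

(3) By \eqref{eq:proj} and \eqref{eq:fibre} the group in question is $\Hom(A\otimes\cO_b[-1],N)$. It vanishes, since $A\otimes\cO_b[-1]\in\cD^{\leq m+1}$ by (2). The last claim follows from \eqref{eq:semi}.
\end{proof}

\begin{corollary}\label{cor:tilt}
For every effective divisor $\Delta$ on $B$, the image of $\cD$ under the autoequivalence $A\mapsto A(\Delta)$ is a tilt of $\cD$ along a torsion pair.
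\end{corollary}
\begin{proof}
Let $A\in\cD^{\leq0}$. The sheaf $\cO_\Delta\cong\cO_\Delta(\Delta)$ is an iterated extension of sheaves $\cO_b$, so $A\otimes\cO_\Delta\in\cD^{\leq0}$. This object is the cone of both $A\to A(\Delta)$ and $A(-\Delta)\to A$. Hence $A(\Delta)\in\cD^{\leq0}$ and $A(-\Delta)\in\cD^{\leq1}$. In other words, $\cD^{\leq-1}\subseteq\cD^{\leq0}(\Delta)\subseteq\cD^{\leq0}$.
\end{proof}

\begin{remark}
For $\cA=\Db(B)$, point (1) of Theorem~\ref{thm:curve} follows from a lemma of Gorodentsev, Kuleshov and Rudakov \cite{GKR}. The idea of deforming along the Picard variety is used for stability conditions in \cite{Po,FLZ} and for semiorthogonal decompositions in \cite{KO}. The hypothesis on the genus is needed. On $\bP^1$, for the bounded $t$-structure whose heart is generated by $\cO$ and $\cO(-1)[2]$, one has $\delta^{\leq0}\cO_b=\cO$.
\end{remark}

\section{The generic degree}

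A $t$-structure on $\cA$ need not induce one on the generic fibre. Theorem~\ref{thm:curve} still allows us to assign a degree to the objects of that fibre.

\begin{definition}
Let $\cD$ be a bounded $t$-structure on a linear subcategory $\cA$, and let $Q\in\cA$ with $Q_\eta\neq0$. The \emph{generic degree} of $Q$ is
\[
\gd_\cD(Q):=\inf\{m\in\bZ\mid Q_\eta\text{ is a direct summand of }A_\eta\text{ for some }A\in\cD^{\leq m}\}.
\]
\end{definition}

\begin{lemma}\label{lem:degree}
\begin{enumerate}
\item $\gd_\cD(Q)$ is an integer, and $\gd_\cD(Q[n])=\gd_\cD(Q)-n$.
\item If $\Theta\colon\cA\to\cA'$ is a linear equivalence, then $\gd_{\Theta\cD}(\Theta Q)=\gd_\cD(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Q\in\cD^{\geq a}\cap\cD^{\leq c}$. Then $\gd_\cD(Q)\leq c$. If $A\in\cD^{\leq a-2}$, then $\Hom(A_\eta,Q_\eta)=0$ by Theorem~\ref{thm:curve}, so $Q_\eta$ is not a summand of $A_\eta$. Hence $\gd_\cD(Q)\geq a-1$. The formula for the shift is clear.

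(2) We claim that $Q_\eta$ is a summand of $A_\eta$ if and only if, for some divisor $\Delta$, there are morphisms $Q(-\Delta)\to A\to Q(\Delta)$ whose composition has vertical cone. Such morphisms restrict to a split monomorphism $Q_\eta\to A_\eta$. Conversely, an inclusion and a retraction can be lifted by \eqref{eq:colim}. The condition in the claim is preserved by $\Theta$ and by its inverse.
\end{proof}

For the rest of this section we fix the following data:
\begin{itemize}
\item a factorisation $X\stackrel{\pi}\to Y\to B$ of $f$, with $Y$ smooth and projective and $\pi_*\cO_X\cong\cO_Y$, so that $\pi_*\pi^*\cong\id$;
\item an involution $\sigma$ of $Y$ lying over an involution of $B$.
\end{itemize}
Note that $\sigma$ restricts to an automorphism of the scheme $Y_\eta$, which in general is not $K$-linear.

\begin{definition}\label{def:symmetric}
A linear subcategory $\cA$ of $\Db(X)$ is \emph{symmetric at} a closed point $b\in B$ if:
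\begin{enumerate}
\item[(i)] $\sigma$ restricts to the identity of the scheme-theoretic fibre $Y_b$;
\item[(ii)] for every $A\in\cA$, the cone $C$ of the counit $\pi^*\pi_*A\to A$ satisfies $C\otimes\cO_b=0$.
\end{enumerate}
\end{definition}

The involution does not have to act on $X$, nor on $\cA$. Nevertheless every bounded $t$-structure almost respects it.

\begin{proposition}\label{prop:symmetry}
Let $\cA$ be symmetric at some point $b$, and let $\cD$ be a bounded $t$-structure on $\cA$. Let $S\in\Db(Y)$ with $S_\eta\neq0$, and let $Q,Q'\in\cA$ satisfy $Q_\eta\cong(\pi^*S)_\eta$ and $Q'_\eta\cong(\pi^*\sigma^*S)_\eta$. Then
\[|\gd_\cD(Q)-\gd_\cD(Q')|\leq1.\]
\end{proposition}
\begin{proof}
Put $m:=\gd_\cD(Q)$. Since $\sigma$ is an involution, it is enough to prove that $\gd_\cD(Q')\leq m+1$.

Choose $A\in\cD^{\leq m}$ such that $Q_\eta$ is a summand of $A_\eta$, and put $G:=\pi_*A$. Then $S_\eta$ is a summand of $G_\eta$. Hence $Q'_\eta$ is a summand of $(\pi^*\sigma^*G)_\eta$.

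Let $N:=\delta^{\geq m+2}Q'$. By condition (i), $\sigma^*G$ and $G$ have isomorphic restrictions to $Y_b$. Using adjunction, formula \eqref{eq:fibre} on $Y$, and condition (ii), we obtain
\begin{align*}
\HB(\pi^*\sigma^*G,N)|_b&\cong\HB(\sigma^*G,\pi_*N)|_b\cong\HB(G,\pi_*N)|_b\\
&\cong\HB(\pi^*\pi_*A,N)|_b\cong\HB(A,N)|_b.
\end{align*}
By Theorem~\ref{thm:curve} the last complex has no cohomology in degree zero. Then \eqref{eq:semi} gives $\Hom((\pi^*\sigma^*G)_\eta,N_\eta)=0$, and so $\Hom(Q'_\eta,N_\eta)=0$. Restricting to $X_\eta$ the triangle
\[\delta^{\leq m+1}Q'\to Q'\to N\stackrel{+1}\to,\]
we see that $Q'_\eta$ is a summand of $(\delta^{\leq m+1}Q')_\eta$.
\end{proof}

\begin{theorem}\label{thm:obstruction}
Let $\Theta\colon\cA'\to\cA$ be a linear equivalence between linear subcategories of $\Db(X)$, each of which is symmetric at some point of $B$. Suppose that there are $S\in\Db(Y)$ with $S_\eta\neq0$, objects $Q,Q'\in\cA'$ and an integer $n$ with $|n|\geq3$ such that
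\[
Q_\eta\cong(\pi^*S)_\eta,\qquad Q'_\eta\cong(\pi^*\sigma^*S)_\eta,\qquad
(\Theta Q)_\eta\cong Q_\eta,\qquad(\Theta Q')_\eta\cong Q'_\eta[n].
\]
Then $\cA$ has no bounded $t$-structure.
\end{theorem}
\begin{proof}
A bounded $t$-structure on $\cA$ has the form $\Theta\cD$, with $\cD$ a bounded $t$-structure on $\cA'$. Proposition~\ref{prop:symmetry} for $\cA'$ gives $|\gd_\cD(Q)-\gd_\cD(Q')|\leq1$. The same proposition applies in $\cA$ to the objects $\Theta Q$ and $\Theta Q'[-n]$. By Lemma~\ref{lem:degree} it gives $|\gd_\cD(Q)-\gd_\cD(Q')-n|\leq1$. Hence $|n|\leq2$, a contradiction.
\end{proof}

\section{A category without bounded $t$-structures}

\begin{numero}\textbf{The fourfold}.\label{num:fourfold}
Let $B$ be an elliptic curve with origin $p$ and with a point $q$ of order two; in characteristic $2$ this means that $B$ is ordinary. The involution $\sigma(b)=-b$ fixes $p$ and $q$.

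Choose a plane $\Pi\subset\bP^3$ and a smooth conic $\Gamma\subset\Pi$. Let $W$ be the blow-up of $\bP^3$ along $\Gamma$. Its exceptional divisor $\Sigma$ is a $\bP^1$-bundle over $\Gamma$, with fibres $\Sigma_\gamma$. The strict transform of $\Pi$ is isomorphic to $\Pi$, and we keep the same name for it. It meets $\Sigma$ transversally along $\Gamma\subset\Pi$, which is a section of $\Sigma\to\Gamma$.

Choose a morphism $t\colon B\to\Gamma\cong\bP^1$ with $t\sigma\neq t$. For $b\in B$, let $\cL_b\subset\Pi$ be the line which cuts out on $\Gamma$ the divisor $t(b)+t(\sigma b)$. These lines form a $\bP^1$-bundle $\cL\subset W\times B$ over $B$. Let
\[Y:=\text{the blow-up of }W\times B\text{ along }\cL.\]
The involution $\id_W\times\sigma$ preserves $\cL$, so it lifts to an involution of $Y$, again denoted by $\sigma$.

The ruled surface $\Sigma\times_\Gamma B\subset W\times B$ has fibre $\Sigma_{t(b)}$ over $b$. Its scheme-theoretic intersection with $\Pi\times B$ is the graph of $t$, which is contained in $\cL$. So it meets $\cL$ in a Cartier divisor, and it is isomorphic to its strict transform $Z\subset Y$. In particular $Z\to B$ is a $\bP^1$-bundle. Finally, let
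\[\pi\colon X\to Y\]
be the blow-up along $Z$, with exceptional divisor $D$ and projection $\rho\colon D\to Z$.
\end{numero}

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item $X$ and $Y$ are projective, and smooth of relative dimension $3$ over $B$.
\item $\sigma$ is the identity on $Y_p$ and on $Y_q$.
\item The curve $Z_\eta\cong\bP^1_K$ is disjoint from $\sigma(Z)_\eta$, and its normal bundle in $Y_\eta$ is $\cO(-1)^{\oplus2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
All the centres are smooth over $B$. This gives (1), and shows that $Y_b$ is the blow-up of $W$ along $\cL_b$. For $b=p,q$ the involution acts on $Y_b$ over the identity of $W$, so it acts trivially. This is (2).

(3) We work over $K$. The morphisms $t$ and $t\sigma$ are two distinct $K$-points $\gamma$ and $\gamma'$ of $\Gamma$. The curves $Z_\eta$ and $\sigma(Z)_\eta$ lie over the disjoint curves $\Sigma_\gamma$ and $\Sigma_{\gamma'}$. The line $\ell:=\cL_\eta$ passes through $\gamma$ and $\gamma'$, so it is not tangent to $\Gamma$ at $\gamma$. As $\Pi$ and $\Sigma$ meet transversally along $\Gamma$, the line $\ell$ is not tangent to $\Sigma$ at $\gamma$.

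The normal bundle $N$ of $\Sigma_\gamma$ in $W_K$ is $\cO\oplus\cO(-1)$, where $\cO$ is the normal bundle of $\Sigma_\gamma$ in $\Sigma$. Choose local parameters at $\gamma$ with $\Sigma_\gamma=\{x=y=0\}$ and $\ell=\{y=z=0\}$. In the chart $y=y'z$ of the blow-up we have $Z_\eta=\{x=y'=0\}$ and $\partial_{y'}=z\partial_y$. Hence the normal bundle $N'$ of $Z_\eta$ is the subsheaf of $N$ of the sections whose value at $\gamma$ lies in the direction of $\ell$.

It follows that $\deg N'=-2$. A non-zero global section of $N$ vanishes nowhere and is tangent to $\Sigma$, so it is not a section of $N'$. Thus $H^0(N')=0$, which forces $N'\cong\cO(-1)^{\oplus2}$.
\end{proof}

Fix a line bundle $\cO_Z(-1)$ of degree $-1$ on the fibres of $Z\to B$, and consider the following sheaves on $X$:
\[E_0:=\cO_D(D)\otimes\rho^*\cO_Z(-1),\qquad E_1:=\cO_D(D).\]
By Orlov's formulas for blow-ups and projective bundles \cite{Or1}, they are $B$-exceptional and
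\[
\Db(X)=\bigl\langle\langle E_0\rangle_B,\langle E_1\rangle_B,\pi^*\Db(Y)\bigr\rangle .
\]
The same formulas hold on the generic fibre. We put
\[
\cG:={}^\perp E_0=\bigl\langle\langle E_1\rangle_B,\pi^*\Db(Y)\bigr\rangle,\qquad
\cG_\eta:=\bigl\langle (E_1)_\eta,\pi^*\Db(Y_\eta)\bigr\rangle\subset\Db(X_\eta).
\]
For $A\in\cG$ the decomposition triangle is
\begin{equation}\label{eq:counit}
\pi^*\pi_*A\to A\to E_1\otimes\HB(A,E_1)^\vee\stackrel{+1}\to.
\end{equation}
The functor
\[\bS:=\bR_{E_0}(-\otimes\omega_X[3])\colon\cG\to\cG\]
is a shift of the Serre functor of $\cG$. By Section~1.IV it is a linear autoequivalence, and $(\bS A)_\eta\cong\bS_\eta(A_\eta)$, where $\bS_\eta$ is the Serre functor of the $K$-linear category $\cG_\eta$.

We compute $\bS_\eta$ by means of the next lemma. It is a form of the periodicity of the decompositions glued along a spherical functor, due to Halpern-Leistner and Shipman \cite{HLS}. We include a proof because we need the exact shifts. Recall from \cite{ST} that an object $T$ of a $K$-linear triangulated category $\cN$ is \emph{$d$-spherical} if $\Hom^\bullet(T,T)\cong K\oplus K[-d]$ and $\Hom(T,N)^*\cong\Hom(N,T[d])$ naturally in $N\in\cN$.

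\begin{lemma}\label{lem:periodic}
Let $\cC=\langle E,\cN\rangle$ be a $K$-linear triangulated category with finite-dimensional spaces $\Hom^\bullet$ and with Serre functor $\bS_\cC$, where $E$ is exceptional. Let $T$ be a $d$-spherical object of $\cN$, with $d\geq1$. Suppose that a morphism $e\colon E\to T$ induces isomorphisms $\Hom^\bullet(T,N)\cong\Hom^\bullet(E,N)$ for all $N\in\cN$. Then
\[\bS_\cC^2E\cong E[d+1]\qquad\text{and}\qquad\bS_\cC^2T\cong T[d+1].\]
\end{lemma}
\begin{proof}
Complete $e$ to a triangle $G\stackrel{g}\to E\stackrel{e}\to T\stackrel{+1}\to$. By hypothesis $\Hom^\bullet(G,\cN)=0$. Since $\Hom^\bullet(T,E)=0$, the space $\Hom^\bullet(G,E)$ is one-dimensional and spanned by $g$. By Serre duality $\Hom^\bullet(\cN,\bS_\cC G)=0$ and $\Hom^\bullet(E,\bS_\cC G)\cong K$. Therefore $\bS_\cC G\cong E$.

Next, $\Hom^\bullet(E,T)\cong K\oplus K[-d]$, and its part of degree zero is spanned by $e$. Applying $\Hom^\bullet(E,-)$ to the triangle we get
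\[\Hom^\bullet(\bS_\cC E,E)\cong\Hom^\bullet(E,G)\cong K[-d-1].\]
So the decomposition triangle of $\bS_\cC E$ has the form $M\to\bS_\cC E\to E[d+1]\stackrel{+1}\to$ with $M\in\cN$. For $N\in\cN$ we have natural isomorphisms
\[
\Hom(N,M)\cong\Hom(N,\bS_\cC E)\cong\Hom(E,N)^*\cong\Hom(T,N)^*\cong\Hom(N,T[d]),
\]
whence $M\cong T[d]$. The connecting morphism $E[d+1]\to T[d+1]$ is not zero, since $\bS_\cC E$ is indecomposable. Hence it is a non-zero multiple of $e[d+1]$, and $\bS_\cC E\cong G[d+1]$.

We conclude that $\bS_\cC^2E\cong E[d+1]$ and $\bS_\cC^2G\cong G[d+1]$. Finally $\bS_\cC^2T$ is the cone of a non-zero morphism $G[d+1]\to E[d+1]$. Such a morphism is a multiple of $g[d+1]$, so its cone is $T[d+1]$.
\end{proof}

The left adjoint of $\pi^*$ is $\pi_*(-\otimes\cO_X(D))$. It sends $E_1$ to
\[S:=\pi_*\cO_D(2D)\in\Db(Y).\]
Since $\cO_D(2D)$ has degree $-2$ on the fibres of $\rho$, the object $S[1]$ is a line bundle on $Z$. We define
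\[\Theta:=\bS^4[-8],\qquad\Theta_\eta:=\bS_\eta^4[-8].\]
Thus $\Theta$ is a linear autoequivalence of $\cG$, and $(\Theta A)_\eta\cong\Theta_\eta(A_\eta)$.

\begin{proposition}\label{prop:theta}
In $\cG_\eta$ we have
\[
\Theta_\eta(E_1)_\eta\cong(E_1)_\eta,\qquad
\Theta_\eta(\pi^*S)_\eta\cong(\pi^*S)_\eta,\qquad
\Theta_\eta(\pi^*\sigma^*S)_\eta\cong(\pi^*\sigma^*S)_\eta[4].
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:geometry}, the local Ext sheaves of $S_\eta$ with itself are the bundles $\cO$, $\cO(-1)^{\oplus2}$ and $\cO(-2)$ on $Z_\eta$, in degrees $0$, $1$ and $2$. So $\Hom^\bullet(S_\eta,S_\eta)\cong K\oplus K[-3]$. By the adjunction formula, $\omega_Y$ is trivial on $Z_\eta$. Hence $S_\eta$ is $3$-spherical in $\Db(Y_\eta)$. We apply Lemma~\ref{lem:periodic} to $\cG_\eta$ and to the unit $(E_1)_\eta\to(\pi^*S)_\eta$. It shows that $\bS_\eta^2$ acts as $[4]$ on both objects, which gives the first two isomorphisms.

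The object $(\pi^*\sigma^*S)_\eta$ is a shifted line bundle on a copy of $\sigma(Z)_\eta$ which does not meet $D_\eta$. In particular $\pi$ is an isomorphism near this curve. Since $\sigma^*\omega_Y\cong\omega_Y$, the bundle $\omega_X$ is trivial on the curve. Therefore $\bS_\eta$ acts on $(\pi^*\sigma^*S)_\eta$ as $[3]$, and $\Theta_\eta$ acts as $[12-8]=[4]$.
\end{proof}

\begin{numero}\textbf{Regluing}.\label{num:regluing}
The $B$-exceptional objects $E_1$ and $\Theta E_1$ agree on the generic fibre. We now construct an object which agrees with $E_1$ on the fibres over $B\setminus\{q\}$ and with $\Theta E_1$ on the fibre over $q$.

By Proposition~\ref{prop:theta} and \eqref{eq:colim}, for some divisor $\Delta$ there is a morphism $E_1(-\Delta)\to\Theta E_1$ with vertical cone. Write this cone as $C_q\oplus C'$, where $C_q$ is supported on $X_q$ and $C'$ on finitely many other fibres. Let $E$ be the fibre of the composition $\Theta E_1\to C_q\oplus C'\to C'$. By the octahedral axiom we have two triangles in $\cG$:
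\[
E_1(-\Delta)\to E\to C_q\stackrel{+1}\to,\qquad\qquad E\to\Theta E_1\to C'\stackrel{+1}\to.
\]
They give
\begin{equation}\label{eq:E}
E_\eta\cong(E_1)_\eta,\qquad E|_{X_b}\cong E_1|_{X_b}\ \text{ for }b\neq q,\qquad E|_{X_q}\cong(\Theta E_1)|_{X_q}.
\end{equation}
By \eqref{eq:fibre} and \eqref{eq:linear}, the object $E$ is $B$-exceptional. We define
\[\cA:=\{A\in\Db(X)\mid\HB(A,E_0)=0=\HB(A,E)\}.\]
\end{numero}

\begin{theorem}\label{thm:main}
There is a semiorthogonal decomposition
\[\Db(X)=\bigl\langle\langle E_0\rangle_B,\langle E\rangle_B,\cA\bigr\rangle\]
whose first two components are equivalent to $\Db(B)$. The admissible subcategory $\cA$ has no bounded $t$-structure.
\end{theorem}
\begin{proof}
The decomposition follows from Section~1.IV, since $E_0$ and $E$ are $B$-exceptional and $E\in{}^\perp E_0$. Put $\cA':=\Theta^{-1}\cA\subset\cG$. Then $\cA$ and $\cA'$ are linear subcategories, and $\Theta\colon\cA'\to\cA$ is a linear equivalence. We verify the hypotheses of Theorem~\ref{thm:obstruction}.

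For $A\in\cA$, formulas \eqref{eq:fibre} and \eqref{eq:E} give
\[\HB(A,E_1)|_p\cong\HB(A,E)|_p=0.\]
For $A\in\cA'$, using also \eqref{eq:linear}, we get
\[\HB(A,E_1)|_q\cong\HB(\Theta A,\Theta E_1)|_q\cong\HB(\Theta A,E)|_q=0.\]
In view of the triangle \eqref{eq:counit} and of Lemma~\ref{lem:geometry}, the category $\cA$ is symmetric at $p$ and the category $\cA'$ is symmetric at $q$.

Let $G\in\Db(Y)$. Since $\HB(\pi^*G,E_1)=0$ and $E_\eta\cong(E_1)_\eta$, the complex $\HB(\pi^*G,E)$ has zero generic stalk. By \eqref{eq:mutation}, the object $\bR_E(\pi^*G)$ belongs to $\cG\cap{}^\perp E=\cA$ and restricts to $(\pi^*G)_\eta$ on the generic fibre. Consider the following objects of $\cA'$:
\[Q:=\Theta^{-1}\bR_E(\pi^*S),\qquad Q':=\Theta^{-1}\bR_E(\pi^*\sigma^*S)[4].\]
They satisfy $(\Theta Q)_\eta\cong(\pi^*S)_\eta$ and $(\Theta Q')_\eta\cong(\pi^*\sigma^*S)_\eta[4]$. As $\Theta_\eta$ is an equivalence, Proposition~\ref{prop:theta} gives $Q_\eta\cong(\pi^*S)_\eta$ and $Q'_\eta\cong(\pi^*\sigma^*S)_\eta$. So Theorem~\ref{thm:obstruction} applies with $n=4$.
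\end{proof}

In particular $\cA$ is not the bounded derived category of an abelian category. It also has no Bridgeland stability condition, even if one drops local finiteness and the support property.

\begin{remark}
The obstruction is global. Over $B\setminus\{q\}$ the conditions which define $\cA$ are those which define $\pi^*\Db(Y)$, and near $q$ they are those which define $\Theta\pi^*\Db(Y)$. Both these categories are equivalent to $\Db(Y)$. Making incompatible choices at two points is the device by which Hironaka \cite{Hi} built a complete variety without ample line bundles; here the generic degree plays the role of the degree of a curve. In a related direction, Nordskova \cite{No} found varieties with disconnected stability manifold, and Ouchi and Yoshida \cite{OY} separate components by spherical twists, using stability conditions in families.
\end{remark}

\begin{remark}
The bound in Proposition~\ref{prop:symmetry} is sharp. Tilt the natural $t$-structure of $\Db(Y)$ along the torsion pair whose torsion class consists of the sheaves supported on $Z$. Then $\cO_Z$ has generic degree $0$, while $\sigma^*\cO_Z$ has generic degree $1$. This is why we use $\bS^4$ in the definition of $\Theta$: with $\bS^2$ one would only get $n=2$.
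\end{remark}

\section{Applications}

\subsection{Products and phantom categories}

Let $V$ be a smooth projective variety. Given admissible subcategories $\cB\subseteq\Db(X)$ and $\cP\subseteq\Db(V)$, we denote by $\cB\boxtimes\cP$ the thick subcategory of $\Db(X\times V)$ generated by the exterior products of their objects. By \cite{Ku}, the exterior products of the components of two semiorthogonal decompositions form a semiorthogonal decomposition of $\Db(X\times V)$.

\begin{theorem}\label{thm:product}
For every non-zero admissible subcategory $\cP$ of $\Db(V)$, the admissible subcategory $\cA\boxtimes\cP$ of $\Db(X\times V)$ has no bounded $t$-structure.
\end{theorem}
\begin{proof}
We apply Theorem~\ref{thm:obstruction} to $X\times V\to Y\times V\to B$ and to the involution $\sigma\times\id_V$. We keep the notation of the proof of Theorem~\ref{thm:main}.

Let $\bR$ be the right adjoint of the inclusion of $\cG\boxtimes\Db(V)$, and put $\bS_V:=\bR(-\otimes\omega_X[3])$. This functor differs from the Serre functor of $\cG\boxtimes\Db(V)$ by a shift and by the autoequivalence $-\otimes\omega_V$. So it is an autoequivalence. By the uniqueness of decomposition triangles it is linear, and $\bS_V(A\boxtimes P)\cong(\bS A)\boxtimes P$. Therefore $\bS_V^4[-8]$ restricts to a linear equivalence $\cA'\boxtimes\cP\to\cA\boxtimes\cP$.

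Condition (ii) of Definition~\ref{def:symmetric} can be checked on generators of a thick subcategory. Hence $\cA\boxtimes\cP$ is symmetric at $p$ and $\cA'\boxtimes\cP$ is symmetric at $q$. For any $0\neq P\in\cP$, the objects $S\boxtimes P$, $Q\boxtimes P$ and $Q'\boxtimes P$ satisfy the remaining hypotheses with $n=4$.
\end{proof}

A non-zero admissible subcategory is a \emph{phantom} if its Grothendieck group and its Hochschild homology vanish. Over $\mathbb C$, Gorchinskiy and Orlov \cite{GO} constructed a \emph{universal} phantom: an admissible subcategory $\cP\subset\Db(V)$ such that $\Db(V')\boxtimes\cP$ is a phantom for every smooth projective variety $V'$.

\begin{corollary}\label{cor:phantom}
There is a phantom category over $\mathbb C$ without bounded $t$-structures.
\end{corollary}
\begin{proof}
Let $\cP$ be a universal phantom. Then $\cA\boxtimes\cP$ is a non-zero semiorthogonal component of the phantom $\Db(X)\boxtimes\cP$, so it is a phantom. Now apply Theorem~\ref{thm:product}.
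\end{proof}

\subsection{Finite-dimensional algebras}

The elliptic curve is essential in our argument, but it can be removed from the ambient category. We use the following two results, which are not needed elsewhere.
\begin{enumerate}
\item[(E)] (Efimov \cite{Ef}.) Let $\cB$ be a smooth and proper dg category over a field. If the class of the diagonal bimodule in $K_0(\cB\otimes\cB^{\mathrm{op}})$ vanishes, then $\cB$ embeds fully faithfully into a proper pretriangulated dg category with a full exceptional collection.
\item[(O)] (Orlov \cite[Theorem~5.8]{Or2}.) A proper pretriangulated dg category with a full exceptional collection embeds fully faithfully into $\Db(M)$, where $M$ is a tower of projective bundles over a point.
\end{enumerate}

\begin{corollary}\label{cor:algebra}
There are a finite-dimensional $\mathbb C$-algebra $\Lambda$ with acyclic quiver and an admissible subcategory of $\Db(\mathrm{mod}\,\Lambda)$ without bounded $t$-structures.
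\end{corollary}
\begin{proof}
Let $\cB=\cA\boxtimes\cP$ with $\cP\subset\Db(V)$ a universal phantom. The category of perfect $\cB$-bimodules is a semiorthogonal component of $\Db(X\times X\times V)\boxtimes\cP$, so its Grothendieck group vanishes. By (E) and (O), $\cB$ embeds into $\Db(M)$ for a tower of projective bundles $M$. The image is admissible, because $\cB$ is saturated \cite{BK,BV}.

We claim that $M$ has a full strong exceptional collection of line bundles. Suppose that $L_1,\dots,L_s$ is such a collection on one floor of the tower, and that the next floor is the bundle of one-dimensional quotients of a vector bundle $\cE$ of rank $r$. After twisting $\cE$ by a sufficiently ample line bundle, the sheaves $L_a^\vee\otimes L_c\otimes\mathrm{Sym}^i\cE$ have no higher cohomology for $0<i<r$. Then the line bundles $L_a\otimes\cO(i)$, $0\leq i<r$, form a full strong exceptional collection on the next floor. This proves the claim.

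By \cite{Bo}, $\Db(M)\simeq\Db(\mathrm{mod}\,\Lambda)$, where $\Lambda$ is the endomorphism algebra of the collection. Its quiver is acyclic.
\end{proof}

Thus, in a recollement whose middle term is the derived category of an algebra of finite global dimension, an outer term may have no bounded $t$-structure.

\subsection{Iterated tilts}

Let $\widehat\cA$ be the localising subcategory of $\mathrm D(\mathrm{Qcoh}\,X)$ generated by $\cA$. It is compactly generated, and its compact objects are the objects of $\cA$. Choose $G$ which generates $\cA$ as a thick subcategory; for instance, project to $\cA$ a generator of $\Db(X)$ \cite{BV}. Let $\cD_G$ be the $t$-structure on $\widehat\cA$ compactly generated by $G$ (see \cite[Section~1]{FMT}). The tilting procedure of \cite{FMT} can start from $\cD_G$, but it never produces a $t$-structure on the compact objects.

\begin{corollary}
Let $\cT$ be a $t$-structure on $\widehat\cA$ such that $(\cD_G,\cT)$ has finite gap, for instance one obtained from $\cD_G$ by finitely many tilts. Then the truncation functors of $\cT$ do not preserve compact objects.
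\end{corollary}
\begin{proof}
We have $G\in\cD_G^{\leq0}$. Since $\Hom(G,G[i])=0$ for $i\ll0$, we also have $G\in\cD_G^{\geq-n}$ for some $n$. Hence every object of $\cA$ is bounded for $\cD_G$, and therefore for $\cT$. If the truncation functors of $\cT$ preserved $\cA$, then $\cT$ would restrict to a bounded $t$-structure on $\cA$. This contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{AGH}

\bibitem[AGH]{AGH} B. Antieau, D. Gepner and J. Heller, \emph{$K$-theoretic obstructions to bounded $t$-structures}, Invent. Math. 216 (2019).

\bibitem[BBD]{BBD} A. Be{\u\i}linson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[Bo]{Bo} A. Bondal, \emph{Representations of associative algebras and coherent sheaves}, Math. USSR-Izv. 34 (1990).

\bibitem[BK]{BK} A. Bondal and M. Kapranov, \emph{Representable functors, Serre functors, and mutations}, Math. USSR-Izv. 35 (1990).

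\bibitem[BV]{BV} A. Bondal and M. Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem[CJS]{CJS} W. Chang, H. Jin and S. Schroll, \emph{Recollements of partially wrapped Fukaya categories and graded gentle algebras}, preprint (2022).

\bibitem[Ef]{Ef} A. Efimov, \emph{Wall finiteness obstruction for DG categories}, preprint (2023).

\bibitem[FMT]{FMT} L. Fiorot, F. Mattiello and A. Tonolo, \emph{A classification theorem for $t$-structures}, arXiv:1412.8679.

\bibitem[FLZ]{FLZ} L. Fu, C. Li and X. Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[GO]{GO} S. Gorchinskiy and D. Orlov, \emph{Geometric phantom categories}, Publ. Math. Inst. Hautes \'Etudes Sci. 117 (2013).

\bibitem[GKR]{GKR} A. Gorodentsev, S. Kuleshov and A. Rudakov, \emph{$t$-stabilities and $t$-structures on triangulated categories}, Izv. Math. 68 (2004).

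\bibitem[HW]{HW} F. Haiden and D. Wu, \emph{A counterexample to the Jordan--H\"older property for polarizable semiorthogonal decompositions}, preprint (2025).

\bibitem[HLS]{HLS} D. Halpern-Leistner and I. Shipman, \emph{Autoequivalences of derived categories via geometric invariant theory}, Adv. Math. 303 (2016).

\bibitem[HRS]{HRS} D. Happel, I. Reiten and S. Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996), no. 575.

\bibitem[Hi]{Hi} H. Hironaka, \emph{An example of a non-K\"ahlerian complex-analytic deformation of K\"ahlerian complex structures}, Ann. of Math. 75 (1962).

\bibitem[HJY]{HJY} T. Holm, P. J{\o}rgensen and D. Yang, \emph{Sparseness of $t$-structures and negative Calabi--Yau dimension in triangulated categories generated by a spherical object}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem[KO]{KO} K. Kawatani and S. Okawa, \emph{Nonexistence of semiorthogonal decompositions and sections of the canonical bundle}, arXiv:1508.00564.

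\bibitem[Ku]{Ku} A. Kuznetsov, \emph{Base change for semiorthogonal decompositions}, Compos. Math. 147 (2011).

\bibitem[KLP]{KLP} A. Kuznetsov, S. Liu and A. Perry, \emph{Inducing $t$-structures on semiorthogonal components}, preprint (2026).

\bibitem[Ne]{Ne} A. Neeman, \emph{Bounded $t$-structures on the category of perfect complexes}, Acta Math. 233 (2024).

\bibitem[No]{No} A. Nordskova, \emph{Disconnected $\mathrm{Stab}(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[Or1]{Or1} D. Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. 41 (1993).

\bibitem[Or2]{Or2} D. Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv. Math. 302 (2016).

\bibitem[OY]{OY} G. Ouchi and T. Yoshida, \emph{Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions}, arXiv:2610.41344.

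\bibitem[Po]{Po} A. Polishchuk, \emph{Constant families of $t$-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).

\bibitem[ST]{ST} P. Seidel and R. Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. 108 (2001).

\bibitem[So]{So} P. Sosna, \emph{Some remarks on phantom categories and motives}, Bull. Belg. Math. Soc. Simon Stevin 27 (2020).

\end{thebibliography}

\end{document}
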